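\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\KK{\mathbb{K}}
\def\Zset{\mathbb{Z}}
\def\Qset{\mathbb{Q}}
\def\Rset{\mathbb{R}}
\def\Cset{\mathbb{C}}
\def\Pset{\mathbb{P}}
\def\MM{\mathcal{M}}
\def\LL{\mathcal{L}}
\def\DD{\mathcal{D}}
\def\UU{\mathcal{U}}
\def\OO{\mathcal{O}}
\def\Om{\Omega}
\def\De{\Delta}
\def\Sig{\Sigma}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\ol{\overline}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\lcor{\langle}
\def\rcor{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
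\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lex}{le}

\begin{document}
\title{Wild automorphisms of quadratic Poisson tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quadratic Poisson tori, birational symplectomorphisms, wild automorphisms, quantum tori, cluster algebras}
\subjclass[2020]{Primary: 14E07; Secondary: 17B63, 13F60, 16W20}

\begin{abstract}
By a theorem of Blanc, every birational Poisson automorphism of a 2-dimensional symplectic torus is a product of monomial maps and cluster mutations. We prove that this fails for every nonzero integral quadratic Poisson structure in dimension at least 3, and in particular for all such symplectic tori of dimension at least 4. It cannot be repaired by adding generators of bounded degree. The same holds, modulo inner automorphisms, for the skew fields of the corresponding quantum tori at transcendental $q$. We also show that auxiliary mutations never help to connect two cluster structures on one symplectic variety. This determines which Poisson automorphisms of an upper cluster algebra are products of monomial maps and mutations, when the bracket is nondegenerate and the exchange matrix has primitive columns.
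\end{abstract}
\maketitle

\section{Introduction}

\subsection{Automorphisms of Poisson function fields}
Let $\KK$ be a field of characteristic 0, $T$ the split torus with coordinates $t_1,\ldots,t_m$, and $\Om$ an integral skewsymmetric form on $\Zset^m$. The formula
\[
\{t^\al,t^\be\}=\Om(\al,\be)\,t^{\al+\be}
\]
makes $\KK(T)$ a Poisson field. The field of fractions of any cluster algebra with a Gekhtman--Shapiro--Vainshtein (GSV) bracket \cite{GSV} has this form.

Levitt and Yakimov \cite{LY}, building on \cite{Y}, studied the unipotent automorphisms $\phi$ of this field for which all $\phi^{\pm1}(t_k)$ are Laurent polynomials. They showed that such $\phi$ only multiply the coordinates by central elements, and deduced the Poisson automorphism groups of open Schubert cells. They also asked how far the Poisson automorphisms of a cluster algebra go beyond toric and cluster transformations \cite[Problem 3.8]{LY}.

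This paper concerns the whole group $\Aut(\KK(T),\Om)$ of Poisson $\KK$-automorphisms. Let $Z=\KK(t^\al : \al\in\rad\Om)$ be the Poisson center. There are two basic families of automorphisms.
\begin{enumerate}
\item A \emph{monomial automorphism} sends each $t_k$ to an element of the form $ct^\al$ with $c\in Z^*$.
\item A \emph{mutation} is given by $t^\al\mapsto t^\al f(t^\be)^{\nu(\al)}$. Here $\be\notin\rad\Om$, $\nu$ is a primitive integral functional proportional to $\Om(\be,-)$, and $f$ is any nonzero rational function over $Z$.
\end{enumerate}
Products of these will be called \emph{tame}, and all other automorphisms \emph{wild}. No exchange matrix is fixed: a tame automorphism may use all directions $\be$ and all coefficients.

For $m=2$, $\Om\neq0$ and $\KK=\Cset$, every automorphism is tame. This was conjectured by Usnich \cite{U} and proved by Blanc \cite{Bl}. We settle the same question in all higher dimensions.

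\subsection{Wildness for Poisson and quantum tori}
Say that $\phi$ has \emph{degree at most $d$} if every $\phi^{\pm1}(t_k)$ is a quotient of two polynomials of degree at most $d$.

\begin{thmA}
Let $m\geq3$ and $\Om\neq0$. For every $d$, the tame automorphisms and the automorphisms of degree at most $d$ generate a proper subgroup of $\Aut(\KK(T),\Om)$. Its complement contains an automorphism which, together with its inverse, is given by subtraction-free expressions with integer coefficients.
\end{thmA}

Thus the group of birational symplectomorphisms of $(\Cset^*)^{2r}$ is generated by the torus, $Sp_{2r}(\Zset)$ and mutations only for $r=1$. For $r\geq2$ it is not even finitely generated over them.

The examples are explicit. The equations
\[
w_1+w_2=x+y+z/x,\qquad w_1w_2=z,\qquad p_i=u(1-w_i/x)
\]
identify the standard symplectic 4-torus birationally with the symmetric square of the 2-torus. We show that the map $\psi_n$ which fixes $w_1,w_2$ and sends
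\[
p_i\mapsto(1+zw_1^n)(1+zw_2^n)(1+zw_i^n)^n\,p_i
\]
is wild for all $n\geq8$. It stays wild after any number of variables is adjoined. By contrast, the Nagata automorphism is wild \cite{SU}, but becomes tame with one more variable \cite{Sm}.

As with the Nagata automorphism, the difficulty is that $\psi_n$ fixes a coordinate $z$, while the factors of a hypothetical factorization need not. We pass the entire factorization to the residue field of a monomial valuation, in which $z$ becomes central. This produces birational maps of a surface over a field that is not algebraically closed. There, $\psi_n$ modifies a ruling at a point of degree $n$, and this ruling is not given by a coordinate of any toric chart. A growth estimate shows that such a modification cannot be undone along other rulings.

Now let $\KK_q(T)$ be the skew field of fractions of the quantum torus with relations $t^\al t^\be=q^{\Om(\al,\be)}t^\be t^\al$, and let $Z$ be its center. Monomial automorphisms and degrees are defined as above, using right fractions. A \emph{mutation} is an automorphism which fixes $Z$ and a monomial $t^\be$, and multiplies each $t_k$ by an element of $Z(t^\be)$. For $m=2$ these include the elementary automorphisms through which Artamonov and Cohn approached the automorphism group \cite{AC}; see also \cite{Fr}.

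\begin{thmB}
Let $m\geq3$, $\Om\neq0$, and let $q\in\KK$ be transcendental over $\Qset$. For every $d$, the inner automorphisms, the monomial automorphisms, the mutations and the automorphisms of degree at most $d$ generate a proper subgroup of $\Aut_\KK\KK_q(T)$.
\end{thmB}

Non-generation theorems are known for higher Cremona groups \cite{BLZ,LS} and their volume preserving subgroups \cite{LoZ}. Those results concern larger groups, and we do not use their invariants. Our surface estimate is of Noether--Fano type and is related to the free product quotients of plane Cremona groups in \cite{LZ,Sc}. The passage to residue fields is a birational counterpart of the restriction to extremal rays in \cite{LY,Y}. For other uses of valuations on Poisson fields, see \cite{HTWZ}.

\subsection{Tame automorphisms of cluster algebras}
Zhou \cite{Zh} found a variety with two cluster structures that are not mutation equivalent. This alone does not give a wild automorphism, because a tame factorization may mutate in directions foreign to both structures. Our last result shows that, under the hypotheses below, this extra freedom is of no use.

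\begin{thmC}
Let $\KK$ be algebraically closed. Let $\UU$ be an upper cluster algebra of geometric type with inverted frozen variables and a nondegenerate GSV bracket. Assume that the columns of its exchange matrix $\wt B$ are primitive vectors. A Poisson automorphism of $\UU$ is tame if and only if it takes a cluster to a cluster, up to multiplying the variables by scalars and Laurent monomials in the frozen variables.
\end{thmC}

For these algebras, the gap in the question of Levitt and Yakimov therefore consists exactly of wild automorphisms, once frozen monomial factors are allowed in cluster transformations.

Theorems A, B and C are proved in Sections \ref{Wild}, \ref{Quant} and \ref{Clus}, respectively. We do not obtain a generating set for $\Aut(\KK(T),\Om)$, and we do not treat algebraic values of $q$.

Throughout, for nonzero elements of a Poisson field we write
\[
\lcor f,g\rcor:=\{f,g\}/(fg).
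\]
This expression turns products in either argument into sums.

\section{A wildness theorem}\label{Wild}

\subsection{Statement of the main result}
Let $K$ be a Poisson field of characteristic 0 with center $Z$.

\begin{definition}
A \emph{chart} of $K$ is a subgroup $\MM\subset K^*$ generated by $Z^*$ and elements $t_1,\ldots,t_{2r}$, such that $K=Z(t_1,\ldots,t_{2r})$ and $(\lcor t_j,t_k\rcor)$ is a nondegenerate integral matrix.
\end{definition}

The monomials $t^\al$ are eigenvectors of the $Z$-linear operators $t_j^{-1}\{t_j,-\}$, with distinct systems of eigenvalues. So they are linearly independent over $Z$, and the ring $Z[\MM]$ is a Laurent polynomial ring. Supports and Newton polytopes of its elements are taken in the lattice $\MM/Z^*$. A proper sublattice generates a proper subfield, so \emph{a chart contained in another chart is equal to it}.

The field $\KK(T)$ has the standard chart $\MM_0=\{ct^\al : c\in Z^*,\ \al\in\Zset^m\}$.

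\begin{definition}
The \emph{width} of a nonzero $P\in Z[\MM]$ is
\[
\max\{|\lcor\al-\al',\be-\be'\rcor| : \al,\al',\be,\be'\in\Supp P\}.
\]
A chart $\MM'$ is \emph{$n$-close} to $\MM$ if $\MM'\subset Z[\MM][P^{-1}]$ for some $P$ of width less than $n$. Two charts are \emph{$n$-adjacent} if each is $n$-close to the other. They are \emph{$n$-connected} if they are joined by a finite chain in which consecutive charts are $n$-adjacent.
\end{definition}

Poisson automorphisms preserve these notions. Hence
\[
G_n:=\{\phi\in\Aut(\KK(T),\Om) : \phi(\MM_0)\text{ is $n$-connected to }\MM_0\}
\]
is a subgroup. It contains the monomial automorphisms, which fix $\MM_0$. It contains the mutations, since a polynomial in $t^\be$ has width 0.

If $\phi$ has degree at most $d$, take for $P$ the product of the numerators and denominators of the $\phi(t_k)$, and do the same for $\phi^{-1}$. These products have degree at most $2md$. So $\phi\in G_n$ as soon as
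\begin{equation}\label{bound}
n>16m^2d^2\max_{j,k}|\lcor t_j,t_k\rcor|.
\end{equation}

Dividing $\Om$ by a positive integer changes neither the automorphism group nor its tame subgroup. Theorem A therefore follows from the next theorem and Lemma \ref{psi} (iii).

\begin{theorem}\label{main}
Assume that $m\geq3$ and that the values of $\Om$ generate $\Zset$. For every $n\geq8$, the automorphism $\psi_n$ constructed in \S\ref{constr} does not belong to $G_n$.
\end{theorem}

\subsection{The automorphisms $\psi_n$}\label{constr}
We use spectral coordinates of the two-particle relativistic Toda chain. The maps $\psi_n$ are modeled on its Baxter operator, which does factor into mutations \cite{SS}.

Let $\sigma$ be the involution of $L=\Qset(w_1,w_2,p_1,p_2)$ that exchanges the two indices. Define $\sigma$-invariant elements $h,z,\pi,u,s,x,y$ by
\begin{equation}\label{gens}
\begin{gathered}
h=w_1+w_2,\qquad z=w_1w_2,\qquad \pi=p_1p_2,\\
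p_i=u-w_is\quad(i=1,2),\qquad x=us^{-1},\qquad y=-\pi(us)^{-1}.
\end{gathered}
\end{equation}
Then $\pi=u^2-hus+zs^2$, that is,
\begin{equation}\label{h}
h=x+y+zx^{-1}.
\end{equation}
So $L$ has degree at most 2 over $\Qset(x,y,z,u)$, and this subfield is $L^\sigma$. Give it the quadratic bracket with $\lcor x,y\rcor=\lcor z,u\rcor=1$, in which $x,y$ commute with $z,u$.

Put $\mu_i=zw_i^n$ and $\De=(1+\mu_1)(1+\mu_2)$. Define an automorphism of $L$ by
\[
\psi_n(w_i)=w_i,\qquad \psi_n(p_i)=\De\,(1+\mu_i)^np_i.
\]
It commutes with $\sigma$, so it acts on $L^\sigma$.

\begin{lemma}\label{psi}
\emph{(i)} The map $\psi_n$ is a Poisson automorphism of $L^\sigma$.

\emph{(ii)} It fixes $z$ and $h$, preserves $\Qset(x,y,z)$, and multiplies $u$ by an element of that field. The element $x'=\psi_n(x)$ satisfies
\begin{equation}\label{xprime}
\frac{x'-w_1}{x'-w_2}=\Big(\frac{1+zw_1^n}{1+zw_2^n}\Big)^n\,\frac{x-w_1}{x-w_2}.
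\end{equation}

\emph{(iii)} Both $\psi_n$ and $\psi_n^{-1}$ are subtraction-free in $x,y,z,u$.
\end{lemma}

\begin{proof}
(i) Write $[f,g]=d\log f\wedge d\log g$. We have $p_i=u(1-w_i/x)$, $[w_i/x,1-w_i/x]=0$, and $(1-w_1/x)(1-w_2/x)=-y/x$. Hence
\[
[w_1,p_1]+[w_2,p_2]=[z,u]+\sum_i[x,1-w_i/x]=[z,u]+[x,y].
\]
Applying $\psi_n$ adds $[z,\De]+\sum_i[w_i^n,1+\mu_i]=\sum_i[\mu_i,1+\mu_i]=0$ to the left side.

(ii) The map $\psi_n$ commutes with the simultaneous rescaling of $p_1$ and $p_2$. This rescales $u$ and fixes $x,y,z$, which gives the first assertion. For \eqref{xprime}, use $p_1/p_2=(x-w_1)/(x-w_2)$.

(iii) For $k\in\Zset$, write $w_i^kp_i=u_k-w_is_k$ with $u_k,s_k\in L^\sigma$. Then $u_{k+1}=zs_k$ and $s_{k+1}=hs_k-u_k$. Multiplying the defining equations for $i=1,2$ now gives
\[
s_{k-1}s_{k+1}=s_k^2+z^{k-1}usy.
\]
Since $s_{-1}=u/z$ and $s_0=s=u/x$, all $u_k$ and $s_k$ are subtraction-free. So is $\De=1+z(w_1^n+w_2^n)+z^{n+2}$, because $w_1,w_2$ are the eigenvalues of $\left(\begin{smallmatrix}y+z/x&x\\y&x\end{smallmatrix}\right)$.

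We have $(1+\mu_i)^{-1}=\De^{-1}(1+z^{n+1}w_i^{-n})$. Thus $\psi_n^{\pm1}$ multiplies $p_i$ by a power of $\De$ and by a Laurent polynomial in $z,w_i$ with positive coefficients. It multiplies $-\pi=usy$ by $\De^{\pm(n+2)}$. So the images of $u$, $s$ and $-\pi$ are subtraction-free, and hence so are those of $x$ and $y$.
\end{proof}

Let $\Om$ be as in Theorem \ref{main}. By the normal form for integral alternating forms, after a monomial change of coordinates the following holds. The radical of $\Om$ is spanned by coordinate vectors. We have $\lcor t_1,t_2\rcor=1$, and $t_1,t_2$ commute with the other coordinates. Either $t_3$ is central, or $\lcor t_3,t_4\rcor=e>0$ and $t_3,t_4$ commute with the other coordinates.

Identify $(t_1,t_2,t_3)$ with $(x,y,z)$, and in the second case identify $t_4$ with $u^e$. Let $\psi_n$ fix the remaining coordinates. By Lemma \ref{psi}, this defines $\psi_n\in\Aut(\KK(T),\Om)$.

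\subsection{Residues of charts}
Fix a chart $\MM_0$ of a Poisson field $K$ and a homomorphism $\ell\colon\MM_0/Z^*\to\Rset$. Let $v$ be the valuation of $K$ with
\[
v\Big(\sum c_\al t^\al\Big)=\min\{\ell(\al) : c_\al\neq0\},\qquad c_\al\in Z.
\]
Since $v(\lcor f,g\rcor)\geq0$ for all $f,g\in K^*$, its residue field $\kappa$ inherits a Poisson bracket. Let $F$ be the center of $\kappa$. For any chart $\MM$ of $K$, put
\[
\ol\MM:=F^*\cdot\{\ol a : a\in\MM,\ v(a)=0\}\subset\kappa^*.
\]

\begin{proposition}\label{residue}
For every chart $\MM$ of $K$, the group $\ol\MM$ is a chart of $\kappa$. If $\MM'$ is $n$-close to $\MM$, then $\ol{\MM'}$ is $n$-close to $\ol\MM$.
\end{proposition}

\begin{proof}
Choose a total group order on $\MM_0/Z^*$ for which $\ell$ is nondecreasing. The least exponent of a Laurent polynomial extends to a valuation $\lex\colon K^*\to\MM_0/Z^*$, and $v=\ell\circ\lex$. For $f,g\in K^*$, the element $\lcor f,g\rcor$ is congruent to the integer $\lcor\lex f,\lex g\rcor$ modulo the maximal ideal of $\lex$. This is clear for Laurent polynomials, and follows for quotients by additivity.

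Therefore $\lex$ induces a homomorphism $\MM/Z^*\to\MM_0/Z^*$ that preserves the forms. It is injective by nondegeneracy. So distinct monomials of $\MM$ have distinct least exponents, and \emph{the value of $v$ on an element of $Z[\MM]$ is the minimum of its values on the terms}.

It follows that the Laurent polynomial ring spanned by $\{a\in\MM : v(a)=0\}$ embeds in $\kappa$. It also generates $\kappa$: an element of value 0 is a quotient of two elements of $Z[\MM]$, and after dividing by a monomial both have value 0. Thus $\kappa$ is the function field of a quadratic Poisson torus over $Z$ with these monomials. Its center is generated by the monomials in the radical, and its standard chart is $\ol\MM$.

Suppose that $\MM'\subset Z[\MM][P^{-1}]$. We may assume that $v(P)=0$. If $a\in\MM'$ has value 0, then for large $N$ the product $aP^N$ is an element of $Z[\MM]$ of value 0. Hence $\ol a\in F[\ol\MM][\ol P^{-1}]$. The support of $\ol P$ is obtained from a subset of $\Supp P$ by factoring out a radical. So its width is at most that of $P$.
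\end{proof}

\subsection{Rulings of rational surfaces}\label{rulings}
Let $F$ be a field of characteristic 0, let $\kappa$ be a rational function field in two variables over $F$, and fix $n\geq8$.

A \emph{model} is a smooth projective $F$-surface $S$ with function field $\kappa$. Curves and points are taken over an algebraic closure $\ol F$. Irreducible curves on different models are identified if they define the same valuation. A \emph{point over} $S$ is a point of $S$ or an infinitely near point; such points are identified across models by their exceptional curves.

A curve or a point is \emph{large} if its Galois orbit has at least $n$ elements. Let $\LL(S)$ be the set of large irreducible curves on $S$.

A \emph{ruling} is a subfield $E=F(h)$ such that $\kappa=E(x)$ for some $x$. An \emph{$E$-bundle} is a model on which $h$ defines a $\Pset^1$-bundle over $\Pset^1$.

\begin{proposition}\label{loop}
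Let $E_1,\ldots,E_N$ be rulings and let $S_j,S_j'$ be $E_j$-bundles. Assume that
\[
\LL(S_j')=\LL(S_{j+1})\ \ (j<N),\qquad\LL(S_N')=\LL(S_1),\qquad\LL(S_1)\neq\LL(S_1').
\]
Then $E_j=E_1$ for some $j>1$.
\end{proposition}

\begin{proof}
Take a counterexample with $N$ minimal. A pair with $\LL(S_j)=\LL(S_j')$ could be deleted. Two consecutive pairs with the same ruling could be replaced by $(S_j,S_{j+1}')$. So neither occurs.

Fix a very ample linear system on $S_1$, defined over $F$, and transport it to all models. For a point $P$ over a model, let $\mathrm{mult}(P)$ be the multiplicity at $P$ of the strict transform of a general member. Let $\rho(S)$ be the maximum of $\mathrm{mult}(P)$ over the large points over $S$, or 0 if there are none. Thus $\rho(S_1)=0$. Let $d_j>0$ be the degree of the linear system on a general fiber of $E_j$.

\smallskip
\emph{Step 1: if $\LL(S)=\LL(S')$, then $\rho(S)=\rho(S')$.}
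Let $V$ be the minimal common resolution of $S$ and $S'$. Suppose that $V\to S$ blows up a large point. Every point infinitely near to it is large, so $V\to S$ contracts a large $(-1)$-curve. By minimality, $V\to S'$ does not contract this curve. It then lies in $\LL(S')\setminus\LL(S)$, a contradiction. So $S$ and $V$ have the same large points over them, and by symmetry so do $S'$ and $V$. In particular, $\rho(S)=\rho(V)=\rho(S')$.

Put $\rho_0=0$ and $\rho_j=\rho(S_j')$. By Step 1, $\rho(S_j)=\rho_{j-1}$ and $\rho_N=0$.

\smallskip
\emph{Step 2: $d_j\leq\rho_{j-1}+\rho_j$.}
The bundles $S_j$ and $S_j'$ have the same horizontal curves. Since $\LL(S_j)\neq\LL(S_j')$, their fibers over some large point $b\in\Pset^1$ are different curves. Near $b$, write $S_j\dashrightarrow S_j'$ as a shortest sequence of elementary transformations, of length $k\geq1$. Say the $i$-th one blows up $P_i$ and contracts the old fiber to $P_i'$.

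Minimality gives $P_{i+1}\neq P_i'$, so $P_{i+1}$ is infinitely near to $P_i$. Hence $P_k$ is a point over $S_j$, while $P_k'$ is a point of $S_j'$. Both are large, because they lie above $b$. Finally, $\mathrm{mult}(P_k)+\mathrm{mult}(P_k')=d_j$.

\smallskip
\emph{Step 3: $n\rho_j^2\leq2d_jd_{j+1}$ for $1\leq j<N$.}
Let $V$ be the minimal common resolution of $S_j'$ and $S_{j+1}$. On $V$, let $H$ be the class of the linear system, and let $f,f'$ be the fiber classes of the two rulings. We have $f^2=f'^2=0$, and $f\cdot f'\geq1$ because the rulings differ. By the Hodge index theorem,
\[
H^2\leq\frac{2(H\cdot f)(H\cdot f')}{f\cdot f'}\leq2d_jd_{j+1}.
\]
On the other hand, $H^2\geq\sum_P\mathrm{mult}(P)^2$, where $P$ runs through the points over $V$. Multiplicities are constant on Galois orbits and $\rho(V)=\rho_j$. So this sum is at least $n\rho_j^2$.

\smallskip
Step 2 gives $\rho_1\geq d_1>\rho_0$. Suppose that $\rho_j>\rho_{j-1}$ and $j<N$. Then $d_j<2\rho_j$ by Step 2, so $d_{j+1}>n\rho_j/4\geq2\rho_j$ by Step 3. Applying Step 2 again gives $\rho_{j+1}>\rho_j$. By induction $\rho_N>0$, a contradiction.
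\end{proof}

Now assume that $\kappa$ is a Poisson field with center $F$. A basis $(x,y)$ of a chart $\MM$, modulo $F^*$, gives a model $\Pset^1\times\Pset^1$. It is an $F(x)$-bundle, and we call the ruling $F(x)$ \emph{toric}. The four boundary curves of this model are not large. So its set of large curves is the set $\LL(\MM)$ of large curves in the torus $\Spec F[\MM]$.

\begin{lemma}\label{adjacent}
Let $\MM,\MM'$ be $n$-adjacent charts of $\kappa$ with $\LL(\MM)\neq\LL(\MM')$. Then they have bases $(x,y)$ and $(x',y')$ with $F(x)=F(x')$.
\end{lemma}

\begin{proof}
By symmetry, assume that there is $C\in\LL(\MM)\setminus\LL(\MM')$. Choose $P$ of width less than $n$ with $\MM'\subset F[\MM][P^{-1}]$. The morphism
\[
\Spec F[\MM][P^{-1}]\to\Spec F[\MM']
\]
is birational. It is also \'etale, since it is Poisson and both brackets are symplectic. So it contracts no curve, and $P$ must vanish on $C$.

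Then $P$ vanishes on all conjugates of $C$. There are at least $n$ of them, and their equations have the same Newton polygon, which is not a point. Newton polygons add under multiplication. So the Newton polygon of $P$ has an edge vector $k\be$ with $k\geq n$ and $\be$ primitive. For $\ga,\ga'\in\Supp P$, the integer $\lcor k\be,\ga-\ga'\rcor$ is divisible by $k$ and has absolute value less than $n$. Hence $\ga-\ga'$ is a multiple of $\be$.

Choose a basis $(x,y)$ of $\MM$ in which $x$ has class $\be$. Then $P$ is a monomial times a polynomial in $x$, so $\MM'\subset F(x)^*y^{\Zset}$. Since $\MM'$ generates $\kappa$, it has a basis $x'=g(x)$, $y'=f(x)y$. Now $F(x',y')=\kappa=F(x,y')$ gives $F(x')=F(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Use the coordinates of \S\ref{constr}. Give weight 0 to $x,y,z$ and to the central coordinates, and give $\Qset$-linearly independent weights to the others. The resulting valuation $v$ is trivial on $Z(x,y,z)$, and this subfield maps isomorphically onto the residue field. Thus
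\[
\kappa=F(x,y),\qquad F=Z(z),
\]
and $F$ is a rational function field over $\KK$ having $z$ as one of its variables.

By Lemma \ref{psi} (ii), $v(\psi_n(t_k))=v(t_k)$ for all $k$. So the residues of $\MM_0$ and $\psi_n(\MM_0)$ are the charts $\MM$ and $\MM'$ of $\kappa$ with bases $(x,y)$ and $(x',y')=(\psi_n(x),\psi_n(y))$.

Suppose that $\psi_n\in G_n$. By Proposition \ref{residue}, $\MM'$ and $\MM$ are $n$-connected. By Lemma \ref{adjacent}, there are then toric rulings $E_2,\ldots,E_N$ and $E_j$-bundles $S_j,S_j'$ which lead from $\LL(\MM')$ to $\LL(\MM)$, with consecutive sets of large curves matching as in Proposition \ref{loop}.

We close up this chain. By \eqref{h}, $E_1=F(h)$ is a ruling. Let $S_1$ and $S_1'$ be the models $\Pset^1\times\Pset^1$ with coordinates $(h,x)$ and $(h,x')$. The following three facts contradict Proposition \ref{loop}.

\smallskip
(1) \emph{$\LL(S_1)=\LL(\MM)$ and $\LL(S_1')=\LL(\MM')$.}
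The torus $\Spec F[\MM]$ is the complement in $S_1$ of the curves $x=0$, $x=\infty$, $h=\infty$ and $h=x+z/x$. They are defined over $F$ and geometrically irreducible, so none is large. The second equality follows by applying $\psi_n$.

\smallskip
(2) \emph{$\LL(S_1)\neq\LL(S_1')$.}
The polynomial $1+zw^n$ is irreducible over $F$ by Eisenstein's criterion. Two of its roots, equal or not, never have product $z$, since that would give $z^{-2}=z^n$. So for a root $w$, the element $b=w+z/w$ has $n$ distinct conjugates, and $z/w$ is not a root.

The fiber $h=b$ of $S_1$ is therefore large. Along it, we may label $w_1,w_2$ so that they specialize to $w,z/w$. The right side of \eqref{xprime} then vanishes, so $x'$ takes the constant value $w$. Hence this fiber is contracted on $S_1'$.

\smallskip
(3) \emph{The ruling $F(h)$ is not toric.}
Otherwise, the second element $f$ of the corresponding basis would satisfy $\{h,f\}=gf$ with $g\in F(h)^*$. We have $\{h,x\}=-xy=x^2-hx+z$. Viewing $f$ as a rational function of $x$ over $F(h)$, we get
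\[
\frac{\partial_xf}{f}=\frac{g}{x^2-hx+z}.
\]
The denominator is irreducible over $F(h)$, so the left side has equal integer residues at its two roots. The right side has opposite nonzero residues there. This is impossible. \qed

\section{Automorphisms of quantum skew fields}\label{Quant}

In this section $q$ is transcendental over $\Qset$. Replacing $q$ by a power, we assume that the values of $\Om$ generate $\Zset$, and we choose coordinates as in \S\ref{constr}. The center $Z$ of $\KK_q(T)$ is generated over $\KK$ by the central coordinates.

\subsection{Semiclassical limits of charts}
Extend the $(q-1)$-adic valuation of $\Qset(q)$ to a real valuation $v$ of $\KK$. Its residue field $\Bbbk$ has characteristic 0. The rule $v(\sum c_\al t^\al)=\min v(c_\al)$ extends $v$ to $\KK_q(T)$, with the same value group and with residue field $\Bbbk(T)$. Let $\OO$ be the valuation ring.

Nonzero elements of the quantum torus commute modulo the normal subgroup $1+(q-1)\OO$ of $\KK_q(T)^*$. They generate $\KK_q(T)^*$, so the quotient group is abelian. This has two consequences. Inner automorphisms preserve $v$ and act trivially on the residue field. Also, for $a,b\in\OO$, the residue of $(ab-ba)/(q-1)$ depends only on $\ol a$ and $\ol b$. It defines a biderivation of $\Bbbk(T)$, which is the quadratic bracket given by $\Om$. The Poisson center is the residue field $\ol Z$ of $Z$.

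For $\Phi\in\Aut_\KK\KK_q(T)$, let $\MM_\Phi$ be the set of residues of the elements $c\,\Phi(t^\al)$ of value 0, where $c\in Z^*$.

\begin{proposition}\label{limit}
Each $\MM_\Phi$ is a chart of $\Bbbk(T)$. Let $\Theta$ be an inner automorphism, a monomial automorphism, a mutation, or an automorphism of degree at most $d$. If $n$ satisfies \eqref{bound}, then $\MM_\Phi$ and $\MM_{\Phi\Theta}$ are $n$-adjacent.
\end{proposition}

\begin{proof}
Rescale the images under $\Phi$ of the noncentral coordinates to elements $t_k'$ of value 0. They satisfy the same relations as the $t_k$, so their residues have a nondegenerate integral matrix of brackets. These residues are therefore algebraically independent over $\ol Z$. Hence
\[
v\Big(\sum c_\al t'^{\,\al}\Big)=\min v(c_\al),\qquad c_\al\in Z.
\]
Every element of $\KK_q(T)$ is a fraction of two such sums. So the residues of the $t_k'$ generate $\Bbbk(T)$ over $\ol Z$, and $\MM_\Phi$ is a chart.

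If $\Theta$ is inner or monomial, the two charts coincide. In the other cases, write $\Theta(t_k)=P_kQ_k^{-1}$ with Laurent polynomials $P_k,Q_k$ over $Z$. Rescale $\Phi(P_k)$ and $\Phi(Q_k)$ to have value 0. Their residues lie in $\ol Z[\MM_\Phi]$, with supports contained in those of $P_k$ and $Q_k$. Inverting the product $P$ of all these residues gives a ring containing $\MM_{\Phi\Theta}$.

For a mutation, each support can be taken on a line parallel to $\be$, so $P$ has width 0. For degree at most $d$, its width is less than $n$ by \eqref{bound}. The same argument applies to $\Phi\Theta$ and $\Theta^{-1}$.
\end{proof}

\subsection{Quantization of $\psi_n$}
The symmetric square description of \S\ref{constr} has a known quantum version \cite{FH,DK}. We verify what we need directly.

Consider the skew field of the quantum torus on $w_1,w_2,p_1,p_2$, where $w_ip_i=qp_iw_i$ and generators with different indices commute. Define $h,z,\pi,u,s,x,y$ by \eqref{gens}, with the factors in the order written there. Then
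\[
\pi=p_1u-w_2p_1s=u^2-w_1su-w_2us+zs^2.
\]
Exchanging the indices and subtracting gives $us=su$. So \eqref{h} remains valid.

Conjugation by $z$ multiplies $u$ and $s$ by $q$, and $\pi$ by $q^2$. Conjugation by $\pi$ fixes $u$ and multiplies $s$ by $q$. It follows that $xy=qyx$ and $zu=quz$, and that $x,y$ commute with $z,u$. The quantum torus with these relations is simple, so $x,y,z,u$ generate a copy $D$ of its skew field. Let $D_0\subset D$ be the skew subfield generated by $x,y,z$.

Put $(\mu)_k=\prod_{j=0}^{k-1}(1+q^{-j}\mu)$ and $\mu_i=zw_i^n$. Define
\[
\Psi_n(w_i)=w_i,\quad\Psi_n(p_1)=(\mu_1)_{n+1}(\mu_2)_1\,p_1,\quad\Psi_n(p_2)=(\mu_1)_1(\mu_2)_{n+1}\,p_2.
\]
The product of the last two elements, in either order, is
\begin{equation}\label{qpi}
\Psi_n(\pi)=(\mu_1)_{n+2}(\mu_2)_{n+2}\,\pi.
\end{equation}
So $\Psi_n$ is an automorphism, and its inverse divides $p_i$ by the same factors. By symmetry, $\Psi_n(p_i)=(a+bw_i)p_i$ for some $a,b\in\Zset[q^{\pm1}][h,z]$. Using $w_i^2=hw_i-z$, we obtain
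\begin{equation}\label{qus}
\Psi_n(u)=au+bzs,\qquad\Psi_n(s)=(a+bh)s-bu.
\end{equation}
Formulas of the same shape hold for $\Psi_n^{-1}$, with coefficients in $\KK(h,z)$.

Thus $\Psi_n^{\pm1}$ sends $u,s$ into $D_0u$ and $\pi$ into $D_0u^2$. So $\Psi_n$ preserves $D_0$ and $D_0u^e$ for every $e$. As in \S\ref{constr}, it defines an automorphism of $\KK_q(T)$ that fixes the remaining coordinates.

\subsection{Proof of Theorem B}
The elements \eqref{qpi} and \eqref{qus} are Laurent polynomials in $x,y,z,u$ over $\Zset[q^{\pm1}]$. At $q=1$ they become the nonzero elements $\psi_n(\pi)$, $\psi_n(u)$ and $\psi_n(s)$. Hence $\MM_{\Psi_n}=\psi_n(\MM_0)$.

Choose $n\geq8$ satisfying \eqref{bound}. If $\Psi_n$ belonged to the subgroup in Theorem B, then $\MM_0$ and $\psi_n(\MM_0)$ would be $n$-connected by Proposition \ref{limit}. This contradicts Theorem \ref{main} over $\Bbbk$. \qed

\section{Applications to cluster algebras}\label{Clus}

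In this section $\KK$ is algebraically closed and $\Om$ is nondegenerate, so $Z=\KK$.

\subsection{Seeds and their divisors}
Call an element $X$ of a chart $\MM$ \emph{primitive} if its class in $\MM/\KK^*$ is primitive. Let $\nu_X\colon\MM\to\Zset$ be the surjective positive multiple of $\lcor X,-\rcor$. The \emph{mutation of $\MM$ at $X$} is the chart
\[
\{a(1+X)^{-\nu_X(a)} : a\in\MM\}.
\]
Every rational function in one variable over $\KK$ is a product of powers of linear factors. So an automorphism $\phi$ is tame if and only if $\phi(\MM_0)$ is obtained from $\MM_0$ by a sequence of such mutations.

The map
\begin{equation}\label{transport}
Y\mapsto Y'=YX^{[b]_+}(1+X)^{-b},\qquad b=\nu_X(Y),\quad[b]_+=\max(b,0),
\end{equation}
is a bijection between the primitive elements of the two charts. On each of the half-spaces $b\geq0$ and $b\leq0$ it agrees with an isometry of the lattices.

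A \emph{seed} $\Sig$ on $\MM$ is a finite family $(X_i)_{i\in I}$ of primitive elements, with repetitions allowed. Its matrix $b_{ij}=\nu_{X_i}(X_j)$ is skew-symmetrizable. To mutate $\Sig$ at $k$, mutate $\MM$ at $X_k$, replace $X_k$ by $X_k^{-1}$, and apply \eqref{transport} to the other members. The matrix and the $X_i$ then change by the mutation rule for $Y$-seeds in \cite{FZ}. Seeds are compared up to relabeling.

For primitive $X$, choose $\tau\in\MM$ with $\nu_X(\tau)=1$. For $r\in\Zset$, define a valuation by
\[
E_{X,r}\Big(\sum f_j\tau^j\Big)=\min_j\big(\ord_{1+X}f_j+rj\big),\qquad f_j\in\KK[\ker\nu_X].
\]
Then $E_{X,0}$ is the divisor $1+X=0$, and $E_{X,-r}=E_{X^{-1},r}$. For $r\geq1$, the valuation $E_{X,r}$ determines $X$ and $r$.

Let $n_\Sig(X)$ be the number of occurrences of $X$ in $\Sig$. Let $\DD(\Sig)$ consist of the prime divisors of $\Spec\KK[\MM]$ and the valuations $E_{X,r}$ with $1\leq r\leq n_\Sig(X)$. These are the divisors of the cluster variety of $\Sig$, in its description as a blowup \cite{GHK}. The next lemma is a form of the invariance of that description.

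\begin{lemma}\label{inv}
Let $\Sig'$ be the mutation of $\Sig$ at $k$, and denote the valuations attached to the new chart by $E'$. Then $E_{X_k,r}=E'_{X_k,r-1}$ for $r\in\Zset$, and $E_{Y,r}=E'_{Y',r}$ for $r\geq1$ and $Y\neq X_k^{\pm1}$. In particular, $\DD(\Sig')=\DD(\Sig)$.
\end{lemma}

\begin{proof}
The first equality holds because $\tau$ is replaced by $\tau/(1+X_k)$.

For the second, let $b=\nu_{X_k}(Y)$. Put $\epsilon=1+X_k$ if $b\leq0$, and $\epsilon=1+X_k^{-1}$ if $b>0$. The map $a\mapsto a\epsilon^{-\nu_{X_k}(a)}$ is an isometry between the charts that takes $Y$ to $Y'$.

Choose $\tau$ with $\nu_Y(\tau)=1$, and localize $\KK[\ker\nu_Y][\tau]$ at the ideal $(1+Y,\tau)$. Since $Y\neq X_k^{\pm1}$, the element $\epsilon$ is a unit in this local ring. So the new chart gives the same local ring. The new parameter $\tau'$ is a unit multiple of $\tau$. Moreover $1+Y'\equiv1+Y$ modulo $\tau$, because either $b=0$ or $\epsilon\equiv1$. For $r\geq1$, such a change of parameters preserves the monomial valuation with weights $(1,r)$.

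Finally, the two tori have the same prime divisors apart from those defined by $1+X_k$.
\end{proof}

\subsection{Removing auxiliary mutations}

\begin{theorem}\label{remove}
Let $\Sig$ and $\Sig'$ be seeds on charts $\MM$ and $\MM'$, with $\DD(\Sig)=\DD(\Sig')$. If $\MM'$ is obtained from $\MM$ by mutations at arbitrary primitive elements, then $\Sig'$ is obtained from $\Sig$ by seed mutations.
\end{theorem}

We use the following facts about a skew-symmetrizable cluster algebra with initial cluster $(a_i)$ and principal coefficients $(c_i)$. Put $\wh c_j=c_j\prod_ia_i^{b_{ij}}$.
\begin{enumerate}
\item[(F1)] The elements $\wh c_j$, formed in each seed, mutate by the rule for $Y$-seeds. Up to a Laurent monomial in the $c_i$, each exchange relation reads $a_ka_k'=(1+\wh c_k)\prod_ia_i^{[-b_{ik}]_+}$. Each cluster variable has the form $a^gF(\wh c)$ in the initial seed, with $F$ a polynomial \cite{FZ}.
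\item[(F2)] Cluster variables are Laurent polynomials with nonnegative coefficients in every cluster. The polynomials $F$ have constant term 1. The vectors $g$ of each cluster form a lattice basis, and the cones they span form a fan \cite{GHKK}.
\item[(F3)] The seeds containing a given set of cluster variables form a connected subgraph of the exchange graph \cite{CL}.
\end{enumerate}
The positivity argument in Step 3 below is a version of the proper Laurent monomial property of \cite{CKLP}.

\begin{proof}
\emph{Step 1: enlarging the seed.}
Let $I_0$ be the index set of $\Sig$. Using the bijections \eqref{transport}, pull back to $\MM$ each element at which the given chain of charts is mutated. Pull back a basis of $\MM'$ as well. Adjoining all these elements to $\Sig$ gives a seed $(X_i)_{i\in I}$. Some mutation sequence takes it to a seed on $\MM'$ whose members generate $\MM'/\KK^*$.

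Among the sequences with this property, choose one for which the union $A$ of $I_0$ and the set of indices used is as small as possible. Let $\Sig_A$ and $\Sig_A'$ be the initial and final seeds restricted to $A$. By Lemma \ref{inv}, $\DD(\Sig_A)=\DD(\Sig_A')$.

If $A=I_0$, then $\Sig_A'$ and $\Sig'$ have the same chart and the same divisors. So they are equal, and we are done. Assume from now on that $A\neq I_0$.

\smallskip
\emph{Step 2: divisors of cluster variables.}
For $f\in\KK(T)^*$, put $\dv f=\sum E(f)E$, summed over $E\in\DD(\Sig_A)$. In each class of equal members of $\Sig_A$, number the indices $1,2,\ldots$, starting with those in $I_0$. If $i\in A$ has number $r_i$, put
\[
D_i=\sum_{r=r_i}^{n_{\Sig_A}(X_i)}E_{X_i,r}.
\]
Put $D_i=0$ for $i\notin A$. The $D_i$ with $i\in A$ are linearly independent, and
\begin{equation}\label{divX}
\dv X_j=\sum_ib_{ij}D_i.
\end{equation}

Mutations at equal members differ only by relabeling. So we may assume that each mutation in our sequence takes place at an index $k\in A$ that is first in its class. After the mutation, put $k$ first in its new class and keep the order of the other indices. Define divisors $D_i'$ for the new seed as above.

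By Lemma \ref{inv}, $D_i'=D_i$ for $i\neq k$, and $D_k+D_k'$ is the sum of all $E_{X_k,r}\in\DD(\Sig_A)$ with $r\in\Zset$. The function $1+X_k$ has order 1 along each of these. Along $E_{Y,r}$ with $Y\neq X_k^{\pm1}$ and $r\geq1$, it has order $r\min(0,\nu_Y(X_k))$. Therefore
\begin{equation}\label{exch}
D_k+D_k'=\dv(1+X_k)+\sum_i[-b_{ik}]_+D_i.
\end{equation}

Consider the cluster algebra with principal coefficients and matrix $(b_{ij})_{i,j\in I}$. For a rational function $R$ that is defined and nonzero at $X=(X_i)$, put
\[
\delta\big(a^gR(\wh c)\big)=\sum_ig_iD_i+\dv R(X).
\]
This is a group homomorphism, and $\delta(c_j)=0$ by \eqref{divX}. By (F1) and induction, the elements $\wh c_j$ of any later seed specialize under $\wh c\mapsto X$ to the corresponding members $X_j$. No denominator vanishes, since these members are nonconstant. Comparing \eqref{exch} with the exchange relations, we see that $\delta$ sends each cluster variable along our sequence to the divisor attached to its index at that stage.

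\smallskip
\emph{Step 3: a common cluster variable.}
Let $W$ be the sum of the elements of
\[
\DD(\Sig_A)\setminus\DD(\Sig)=\DD(\Sig_A')\setminus\DD(\Sig').
\]
The left side shows that $W=\sum_{i\in J}D_i$ for a nonempty set $J\subset A\setminus I_0$. Indeed, take the first index outside $I_0$ in each class that has one. In the same way, the right side shows that $W$ is a sum of divisors attached to indices of the final seed. So $W=\delta(a')$ for a product $a'=a^gF(\wh c)$ of variables of the final cluster.

The Laurent polynomial $F(X)\in\KK[\MM]$ then vanishes on no divisor of the torus, so it is a monomial. It is therefore a scalar multiple of $X^\ga$ for some exponent $\ga$ of $F$. Write $a^g\wh c^{\,\ga}=c^\ga a^\eta$. This element has the same image $W$ under $\delta$. Hence $\eta_i=1$ for $i\in J$, and $\eta_i=0$ for $i\in A\setminus J$.

The $a_i$ with $i\notin A$ belong to the final cluster. So, by (F2),
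\[
c^\ga a^\eta/a'=\wh c^{\,\ga}/F(\wh c)
\]
is a Laurent polynomial with nonnegative coefficients in the final cluster and the $c_i$. It is at most 1 for all positive real values of these variables, so it is constant. As $F$ has constant term 1, we get $F=1$ and $\ga=0$.

Each factor of $a'$ is thus a Laurent monomial in the initial cluster. Its exponents are nonnegative, by the Laurent property in the adjacent clusters. The positive orthant is a cone of the fan in (F2), so each factor is an initial cluster variable. Since $a'=a^\eta$, the final cluster contains $a_i$ for every $i\in J$.

\smallskip
\emph{Step 4: conclusion.}
By (F3), the final seed with principal coefficients can be reached, up to relabeling, using only indices in $A\setminus J$. Specializing its elements $\wh c_j$, we see that the new sequence takes $(X_i)_{i\in I}$ to the same family as the old one. Its final chart therefore contains $\MM'$, and so equals $\MM'$. This contradicts the minimality of $A$.
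\end{proof}

\subsection{Proof of Theorem C}
Let $(t_1,\ldots,t_m)$ be the initial cluster. For each mutable index $k$, put $X_k=\prod_it_i^{b_{ik}}$. These elements are primitive by assumption, so they form a seed $\Sig$ on $\MM_0$. Compatibility of the bracket with $\wt B$ says that $\nu_{X_k}(t_j)=\delta_{jk}$. Hence the mutations of $\Sig$ are the usual cluster mutations, and the resulting charts consist of the scalar multiples of Laurent monomials in the clusters.

By Lemma \ref{inv}, $\DD(\Sig)$ is the set of prime divisors of all cluster tori. So $\UU$ is the intersection of the corresponding valuation rings, and is a Krull domain. Each of these rings is a localization of $\UU$, because the coordinate rings of the cluster tori are. Thus $\DD(\Sig)$ is the set of valuations of the height one primes of $\UU$.

Every Poisson automorphism $\phi$ of $\UU$ therefore satisfies $\DD(\phi(\Sig))=\DD(\Sig)$. If $\phi$ is tame, Theorem \ref{remove} shows that $\phi(\Sig)$ is the seed of some cluster $(t_1',\ldots,t_m')$, suitably labeled. Each $\phi(t_j)$ is then a scalar times a Laurent monomial in this cluster. The exponent of a mutable variable $t_k'$ in it is
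\[
\nu_{\phi(X_k)}(\phi(t_j))=\delta_{jk}.
\]
This is the asserted form. Conversely, if $\phi$ has this form, then $\phi(\MM_0)$ is the chart of a cluster, so $\phi$ is tame. \qed

\begin{thebibliography}{99}
\bibitem{AC} V. A. Artamonov and P. M. Cohn, \emph{The skew field of rational functions on the quantum plane}, J. Math. Sci. \textbf{93} (1999), 824--829.
\bibitem{Bl} J. Blanc, \emph{Symplectic birational transformations of the plane}, Osaka J. Math. \textbf{50} (2013), 573--590.
\bibitem{BLZ} J. Blanc, S. Lamy and S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. \textbf{226} (2021), 211--318.
\bibitem{CL} P. Cao and F. Li, \emph{The enough $g$-pairs property and denominator vectors of cluster algebras}, Math. Ann. \textbf{377} (2020), 1547--1572.
\bibitem{CKLP} G. Cerulli Irelli, B. Keller, D. Labardini-Fragoso and P.-G. Plamondon, \emph{Linear independence of cluster monomials for skew-symmetric cluster algebras}, Compos. Math. \textbf{149} (2013), 1753--1764.
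\bibitem{DK} P. Di Francesco and R. Kedem, \emph{Difference equations for graded characters from quantum cluster algebra}, Transform. Groups \textbf{23} (2018), 391--424.
\bibitem{FZ} S. Fomin and A. Zelevinsky, \emph{Cluster algebras IV: Coefficients}, Compos. Math. \textbf{143} (2007), 112--164.
\bibitem{Fr} S. Fryer, \emph{The $q$-division ring and its fixed rings}, arXiv:1310.5071.
\bibitem{FH} V. Futorny and J. T. Hartwig, \emph{Solution of a $q$-difference Noether problem and the quantum Gelfand--Kirillov conjecture for $\mathfrak{gl}_N$}, Math. Z. \textbf{276} (2014), 1--37.
\bibitem{GSV} M. Gekhtman, M. Shapiro and A. Vainshtein, \emph{Cluster algebras and Poisson geometry}, Mosc. Math. J. \textbf{3} (2003), 899--934.
\bibitem{GHK} M. Gross, P. Hacking and S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.
\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018), 497--608.
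\bibitem{HTWZ} H. Huang, X. Tang, X. Wang and J. J. Zhang, \emph{Poisson valuations}, preprint, 2023.
\bibitem{LZ} S. Lamy and S. Zimmermann, \emph{Signature morphisms from the Cremona group over a non-closed field}, J. Eur. Math. Soc. \textbf{22} (2020), 3133--3173.
\bibitem{LY} J. Levitt and M. Yakimov, \emph{Rigidity of quadratic Poisson tori}, arXiv:1609.06770.
\bibitem{LS} H.-Y. Lin and E. Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. \textbf{199} (2024), 445--478.
\bibitem{LoZ} K. Loginov and Z. Zhang, \emph{Birational invariants of volume preserving maps}, preprint, 2024.
\bibitem{Sc} J. Schneider, \emph{Relations in the Cremona group over a perfect field}, Ann. Inst. Fourier \textbf{72} (2022), 1--42.
\bibitem{SS} G. Schrader and A. Shapiro, \emph{On $b$-Whittaker functions}, arXiv:1806.00747.
\bibitem{SU} I. P. Shestakov and U. U. Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. \textbf{17} (2004), 197--227.
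\bibitem{Sm} M. K. Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra \textbf{58} (1989), 209--212.
\bibitem{U} A. Usnich, \emph{Symplectic automorphisms of $\Cset\Pset^2$ and the Thompson group $T$}, arXiv:math/0611604.
\bibitem{Y} M. Yakimov, \emph{Rigidity of quantum tori and the Andruskiewitsch--Dumas conjecture}, Selecta Math. \textbf{20} (2014), 421--464.
\bibitem{Zh} Y. Zhou, \emph{Cluster structures and subfans in scattering diagrams}, SIGMA \textbf{16} (2020), 013.
\end{thebibliography}
\end{document}
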